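\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Constant Fundamental Solutions and Mapping Properties of Parabolic Semielliptic Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A uniformly parabolic equation is constructed on the torus $\T^n$, $n\geq2$, all of whose solutions become exactly constant in finite time. The coefficients are smooth in space and H\"older continuous of every order below one in time. Their modulus of continuity misses the condition for backward uniqueness only by iterated logarithms. Repeated periodically in time, the operator is an isomorphism between exponentially weighted Sobolev spaces for every weight but one. The construction covers semielliptic operators of arbitrary even orders in the space variables. Versions are given for continuous scalar conductivities and for incompressible drifts.
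\end{abstract}

\noindent\textbf{Keywords:}\ Semielliptic Operator, Parabolic Equation, Fundamental Solution, Backward Uniqueness, Isomorphism

\section{Introduction}

Let $n\geq2$, let $m_1,\ldots,m_n$ be positive integers, and let $\T^n=(\R/2\pi\Z)^n$. On functions $u=u(x,t)$, $x\in\T^n$, we consider the operator
\begin{equation}
\mathcal{L}u=\partial_tu+\sum_{i,j=1}^n(-1)^{m_i}\partial_i^{m_i}\left(a_{ij}(x,t)\,\partial_j^{m_j}u\right).\label{op}
\end{equation}
The matrix $A=(a_{ij})$ is real, symmetric, bounded and uniformly positive definite. Thus $\mathcal{L}$ is \textit{semielliptic}, of order $2m_j$ in $x_j$ and of order one in $t$. The most important case is $m_1=\cdots=m_n=1$, when $\mathcal{L}u=0$ is the equation of heat conduction
\begin{equation}
\partial_tu=\dv(A\nabla u).\label{heat}
\end{equation}

For $A=I$ the fundamental solution of $\mathcal{L}$ is
\begin{equation}
F(x,t;y,t')=(2\pi)^{-n}\sum_{k\in\Z^n}e^{ik\cdot(x-y)-(t-t')\sigma(k)},\qquad
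\sigma(k)=\sum_{j=1}^nk_j^{2m_j}.\label{series}
\end{equation}
No term of this series ever disappears. Each term also obstructs invertibility: between Sobolev spaces on $\T^n\times\R$ with weight $e^{st}$, the operator fails to be an isomorphism precisely at the infinitely many \textit{exceptional weights} $s=\sigma(k)$. The term $k=0$ reflects conservation of the mean, which holds for every $A$. We ask how much of the rest is forced by semiellipticity alone.

The answer is that none of it is. We construct (Theorem \ref{main}) a matrix $A$, equal to $I$ outside $0<t<1$, for which
\begin{equation}
F(x,1;y,0)=(2\pi)^{-n}\qquad\text{for all }x,y\in\T^n.\label{const}
\end{equation}
In other words, \textit{every} solution of $\mathcal{L}u=0$ with initial data at $t=0$ is constant for $t\geq1$. The matrix has the form $A=B(t)+G(x,t)$, where
\begin{itemize}
\item $G\in C^\infty(\T^n\times\R)$,
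\item $B$ is diagonal and independent of $x$,
\item $B$ has modulus of continuity $C\mu$, where for small $h>0$
\begin{equation}
\mu(h)=h\,\log\frac1h\,\left(\log\log\frac1h\right)^3.\label{mu}
\end{equation}
\end{itemize}
The power of the logarithm in (\ref{mu}) is sharp, since with the modulus $h\log(1/h)$ not even one nonconstant solution of (\ref{heat}) can become constant. If one asks only that $F(\cdot,1;\cdot,0)$ have finite rank, then $A$ may be taken arbitrarily close to $I$.

When $A$ is continued periodically in $t$, the only solutions of $\mathcal{L}u=0$ on $\T^n\times\R$ are constants, whatever growth is allowed. Moreover
\begin{equation}
\mathcal{L}:W_s^{\ell,2}(\T^n\times\R)\longrightarrow W_s^{0,2}(\T^n\times\R)\label{mapit}
\end{equation}
is then an isomorphism if and only if $s\neq0$ (Theorem \ref{mapping}, before which these spaces are defined). In the second order case we also obtain (\ref{const}) with a continuous \textit{scalar} conductivity, and with constant diffusivity and an incompressible drift having a bounded stream matrix (Theorem \ref{scalar}). For coefficients with all derivatives bounded, where (\ref{const}) is impossible, we make all solutions approach their means at the rate $\exp(-e^{ct/\log t})$. This is optimal except possibly for the logarithm (Theorem \ref{smooth}).

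McOwen \cite{MC} determined the behavior of the Laplacian on weighted Sobolev spaces in $\R^n$, and Hile and Mawata \cite{HM} that of the heat operator. Hile \cite{HI} gave an explicit fundamental solution for a class of semielliptic systems with constant coefficients, and used it to find the exact interval of weights for which they are isomorphisms. On cylinders the corresponding theory goes back to Agmon and Nirenberg \cite{AN1}. Lockhart and McOwen \cite{LM} treat elliptic operators whose coefficients have limits at infinity. In these works the obstructions are read off from polynomial or exponential solutions of a model operator. For coefficients periodic in time their place is taken by Floquet solutions, whose existence and completeness for parabolic equations is a delicate matter; see Kuchment \cite{KU}. Kostianko and Zelik \cite{KZ} found a time periodic parabolic system all of whose solutions decay faster than exponentially, though none vanishes in finite time.

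Whether a solution can vanish in finite time is the problem of backward uniqueness. Lions and Malgrange \cite{LIM} showed that it cannot if the coefficients are Lipschitz in $t$. For second order equations with coefficients of class $C^2$ in $x$, Del Santo and Prizzi \cite{DP} extended this to every modulus of continuity $\mu_0$ satisfying the Osgood condition $\int_0dh/\mu_0(h)=\infty$. Single solutions with doubly exponential decay have been constructed by Krymskii, Logunov and Pagano \cite{KLP} and by Rowan \cite{RO}.

The work closest to ours is that of Miller \cite{MI}. Following an elliptic example of Pli\'s \cite{PL}, he produced an equation (\ref{heat}) with H\"older coefficients and \textit{one} nonzero solution vanishing in finite time. Mandache \cite{MA} reached every H\"older exponent below one. In these examples the solution is handed from one Fourier mode to another while the axes are alternately stretched, and we use the same idea. There, however, the coefficients are computed from the chosen solution, and nothing is learned about the others. To our knowledge no uniformly parabolic equation was known whose fundamental solution has finite rank.

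Our task is to steer exactly, with one coefficient matrix, all modes with $\sigma(k)\leq M$ at once. The new ingredient, in Section \ref{secmoment}, is that the linearized problem can be solved at a cost $\exp(M^{1-c})$, with $c>0$, even when the number of modes far exceeds $M$. A difference in decay rates of order nearly $M$ then pays this cost in a time that is a negative power of $M$. We combine this with three devices from control theory: the moment method of Fattorini and Russell \cite{FR}, the alternation of control and free decay of Lebeau and Robbiano \cite{LR}, and a superlinear iteration like that of Alabau-Boussouira, Cannarsa and Urbani \cite{ACU} for a single solution.

The method relies on periodicity in $x$. We do not know whether (\ref{mu}) can be replaced by an arbitrary modulus violating the Osgood condition, nor whether Theorem \ref{mapping} can hold with smooth coefficients. The final section contains examples.

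\section{Notation and Preliminaries}

We write $\ell=2\max_jm_j$ and $\D u=(\partial_1^{m_1}u,\ldots,\partial_n^{m_n}u)$, so that $\mathcal{L}=\partial_t+\D^*A\D$. The norm $\|\cdot\|$ and inner product of $L^2(\T^n)$ are normalized to make the modes $e_k=e^{ik\cdot x}$ orthonormal. We have
\[
\D e_k=\xi(k)e_k,\qquad \xi(k)=\left((ik_1)^{m_1},\ldots,(ik_n)^{m_n}\right)^T,\qquad|\xi(k)|^2=\sigma(k).
\]
Let $E_\Lambda$ be the span of the modes with $\sigma(k)\leq\Lambda$, and $\Pi_\Lambda$ the orthogonal projection onto it. Thus $\Pi_0f$ is the mean of $f$. A set $S\subset\Z^n$ is \textit{symmetric} if $S=-S$.

Let $A$ be real, bounded and measurable, with uniformly positive symmetric part. For each $f\in L^2(\T^n)$ the problem $\mathcal{L}u=0$, $u(t')=f$ has a unique weak solution, continuous in $t\geq t'$ with values in $L^2$, and with $\D u$ square integrable over bounded time intervals. We write $u(t)=U(t,t')f$. The fundamental solution is the kernel of $U(t,t')$ with respect to Lebesgue measure.

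The operators $U(t,t')$ are contractions. They commute with complex conjugation, fix constants, and preserve means. If the Fourier series of $A$ in $x$ contains only integer multiples of a vector $q$, they also preserve each space
\[
X_k=\overline{\operatorname{span}}\,\{e_{k+lq}:l\in\Z\}.
\]

We build $A$ by placing end to end coefficients defined on bounded time intervals. The length of such an interval is the \textit{duration} of the coefficient, and the solution operator across it is its \textit{evolution operator}. A coefficient independent of $x$ multiplies each mode by a positive number. Under the constant coefficient $\diag(b)$, $b\in\R^n$, the mode $e_k$ decays at the rate
\[
\lambda_b(k)=\sum_{j=1}^nb_jk_j^{2m_j}.
\]
We often add infinitely many smooth functions with disjoint compact supports in time. If for each $p$ their $C^p$ norms have a common bound, then the sum is smooth and obeys the same bounds.

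Constants $c,C$ may depend on $n$, $m_1,\ldots,m_n$, and on an upper bound $\beta$ for the numbers $|b_j|$. Constants $C_p$ may depend also on the order $p$ of differentiation.

\begin{lemma}
\label{pert}Let $B=B(t)\geq\frac34I$ and $H=H(x,t)$ be bounded real symmetric matrices on $0\leq t\leq T$, with $\|H\|_\infty\leq\frac14$. Let $U$ and $U^0$ be the evolution operators of $B+H$ and $B$. Then
\[
\|U-U^0\|\leq C\|H\|_\infty,\qquad\|U-U^0-U^1\|\leq C\|H\|_\infty^2,
\]
where $U^1$ commutes with conjugation and
\begin{equation}
\langle U^1e_k,e_{k'}\rangle=-e^{-\Phi(k',T)}\int_0^Te^{\Phi(k',t)-\Phi(k,t)}\,\xi(k')^*\widehat H(k'-k,t)\,\xi(k)\,dt.\label{first}
\end{equation}
Here $\Phi(k,t)=\int_0^t\xi(k)^*B(t')\xi(k)\,dt'$, and $\widehat H$ denotes Fourier coefficients in $x$.
\end{lemma}

\begin{proof}
If $\partial_tv+\D^*B\D v=\D^*\Psi$ and $v(0)=0$, the energy inequality bounds $\|v(T)\|$ and the space-time $L^2$ norm of $\D v$ by a constant times that of $\Psi$. Let $u$ and $u^0$ be the solutions for $B+H$ and $B$ with the same data $f$. The space-time norm of $\D u$ is at most $C\|f\|$, and $v=u-u^0$ corresponds to $\Psi=-H\D u$. This gives the first bound.

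Let $u^1$ correspond to $\Psi=-H\D u^0$, and set $U^1f=u^1(T)$. Then $v-u^1$ corresponds to $\Psi=-H\D v$, which gives the second bound. Formula (\ref{first}) is Duhamel's formula for the Fourier coefficients of $u^1$.
\end{proof}

\section{A Moment Problem}\label{secmoment}

To prescribe the entries (\ref{first}) we must solve a moment problem in $t$. If $B$ is constant, many of the exponentials may coincide. We separate them by a very small oscillation of $B$. The cost will depend on the number of distinct exponents and of distinct values of each coordinate, and not on the total number of moments.

\begin{lemma}
\label{moment}Fix a dimension $n'$ and a bound $\beta$. Let $\Theta$ be sufficiently large, and let $d\leq\Theta$ be a positive integer. There is $w\in C_0^\infty((0,1/\Theta),\R^{n'})$, with $\|w\|_{C^p}\leq C_p/\Theta$ for all $p$, having the following property.

Let $Y\subset\Z^{n'}\cap[-4\Theta,4\Theta]^{n'}$ and $b\in[-\beta,\beta]^{n'}$. Suppose that each coordinate takes at most $d$ values on $Y$, and that $b\cdot y$ takes at most $N$ values, at mutual distances at least $1$. Then for each $y\in Y$ there is $\varphi_y\in C_0^\infty(0,1/\Theta)$ with
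\begin{gather}
\int\varphi_y(t)\,e^{(tb+w(t))\cdot y'}\,dt=\delta_{yy'}\qquad(y'\in Y),\label{biorth}\\
\|\varphi_y\|_{C^p}\leq C_p\Theta^{Cp}\exp\left(C(N+d)\log^2\Theta\right).\label{cost}
\end{gather}
\end{lemma}

\begin{proof}
Divide $(0,1/\Theta)$ into equal intervals indexed by $\alpha\in\{0,\ldots,d-1\}^{n'}$, and let $I_\alpha$ be their middle thirds. These have length at least $\Theta^{-C}$. Put $h=\exp(-\log^2\Theta)$. Using rescaled cutoff functions, choose $w$ with $w=h\alpha$ on $I_\alpha$ and
\[
\|w\|_{C^p}\leq C_ph\,\Theta^{C(p+1)}\leq C_p/\Theta.
\]

Fix $y\in Y$ and set $\nu=b\cdot y$. We may assume $N\leq C\Theta$. Let $P$ be the Lagrange polynomial equal to $1$ at $\nu$ and to $0$ at the other values $b\cdot y'$. Its degree is less than $N$, and the moduli of its coefficients have sum at most $(C\Theta)^N$. Take $\chi\in C_0^\infty(0,1)$ with integral one and $|\chi^{(p)}|\leq C^{p+1}(p!)^2$, for instance a multiple of $\exp(-1/(t-t^2))$. Let $\chi_\alpha$ be its rescaling to $I_\alpha$, again with integral one, and set
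\[
\psi_\alpha=P(-\partial_t)\left(e^{-\nu t}\chi_\alpha\right).
\]
Integration by parts shows that $\int\psi_\alpha e^{tb\cdot y'}dt$ is $1$ if $b\cdot y'=\nu$, and is $0$ for the other $y'\in Y$. Since $|\nu t|\leq C$ and $(N+p)!\leq2^{N+p}N!\,p!$, we have $\|\psi_\alpha\|_{C^p}\leq C_p\Theta^{C(N+p)}$.

For each $j$, the numbers $e^{hy_j'}$, $y'\in Y$, lie in $[\frac12,2]$, and distinct ones differ by at least $h/2$. Let $P_j$ be the Lagrange polynomial equal to $1$ at $e^{hy_j}$ and to $0$ at the others. Then
\[
\prod_jP_j(z_j)=\sum_\alpha c_\alpha z^\alpha,\qquad\sum_\alpha|c_\alpha|\leq(6/h)^{n'd}.
\]
The function $\varphi_y=\sum_\alpha c_\alpha\psi_\alpha$ satisfies (\ref{cost}). The integral in (\ref{biorth}) vanishes if $b\cdot y'\neq\nu$, and otherwise equals $\prod_jP_j(e^{hy_j'})=\delta_{yy'}$.
\end{proof}

For the rest of this section and the next we fix the following data:
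\begin{itemize}
\item integers $1\leq Q\leq L$,
\item a vector $b\in\R^n$ with $1\leq b_j\leq\beta$ and $Qb_j\in\Z$,
\item a vector $q$ whose components are all \textit{nonzero} integer multiples of $L$,
\item a number $M$, sufficiently large in terms of $n$, $m_1,\ldots,m_n$ and $\beta$ only.
\end{itemize}
We set
\begin{equation}
Z=\frac QLM+M^{1/2}.\label{zee}
\end{equation}
The letter $S$ denotes a symmetric subset of $\{k:0<\sigma(k)\leq M\}$. A family $(r_k)_{k\in S}$ in $L^2(\T^n)$ is \textit{admissible of size} $\eps$ if
\[
\|r_k\|\leq\eps,\qquad r_{-k}=\overline{r_k},\qquad\langle r_k,1\rangle=\langle r_k,e_k\rangle=0,\qquad r_k\in X_k.
\]
A \textit{control} is a smooth real symmetric matrix $G(x,t)$ whose Fourier series in $x$ contains only integer multiples of $q$. Its evolution operator is that of $\diag(b)+G$. A superscript $0$ indicates the evolution operator of $\diag(b)$ for the same duration.

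\begin{lemma}
\label{linear}There is a constant $C_0\geq1$ such that the following holds. Let $\Theta\geq M$, put
\[
\Gamma=\Gamma(\Theta)=\exp\left(C_0Z\,(\Theta/M)^{1-1/\ell}\log^2\Theta\right),
\]
and let $(r_k)$ be admissible of size $\eps\leq\Gamma^{-2}$. Then there is a control $G$ of duration $1/\Theta$, vanishing near the ends of its interval, with $\|G\|_{C^p}\leq C_p/\Theta$, whose evolution operator satisfies
\begin{equation}
\|U-U^0\|\leq\Gamma\eps,\qquad\left\|\Pi_\Theta\left(Ue_k-U^0(e_k+r_k)\right)\right\|\leq\Gamma^2\eps^2\quad(k\in S).\label{lin}
\end{equation}
\end{lemma}

\begin{proof}
Take $w$ from Lemma \ref{moment}, with $n'=n$ and $d=\lceil3M^{1/2}\rceil$, and let $B(t)=\diag(b+w'(t))$. As $w$ vanishes at both ends, $B$ has the evolution operator $U^0$.

For $l\geq1$ let $S_l=\{k\in S:0<\sigma(k+lq)\leq\Theta\}$. This set is empty for $l>2\Theta$. For $k\in S_l$ define
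\[
y_j(k)=(k_j+lq_j)^{2m_j}-k_j^{2m_j}.
\]
With $k'=k+lq$, the exponential under the integral in (\ref{first}) is $e^{(tb+w(t))\cdot y(k)}$.

We check the hypotheses of Lemma \ref{moment} for $Y=y(S_l)$. Since $q_j\neq0$, the integer $y_j$ is a strictly monotone function of $k_j$. Thus $y$ is one-to-one, and each $y_j$ takes at most $d$ values, all of modulus at most $\Theta$. By the mean value theorem the oscillation of $y_j$ on $S_l$ is at most
\[
CM^{1/(2m_j)}\Theta^{1-1/(2m_j)}\leq CM(\Theta/M)^{1-1/\ell}.
\]
Each $y_j$ is divisible by $L$, so $b\cdot y$ is an integer multiple of $L/Q\geq1$. We may therefore take
\[
N\leq1+C\frac QLM(\Theta/M)^{1-1/\ell}.
\]

For $k\in S_l$ there is a complex symmetric matrix $R_{k,l}$, of norm at most $2$, with $\xi(k+lq)^*R_{k,l}\,\xi(k)=1$. Indeed, the vectors $u=\xi(k+lq)$ and $v=\overline{\xi(k)}$ have length at least one, and we may take
\[
R_{k,l}=\frac{uv^T+vu^T}{|u|^2|v|^2+|u^*v|^2}.
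\]
Using the functions $\varphi_y$ belonging to $y(S_l)$, put
\[
H_l(t)=-\sum_{k\in S_l}\langle r_k,e_{k+lq}\rangle\,\varphi_{y(k)}(t)\,R_{k,l},\qquad H=\sum_{l\geq1}\left(H_l\,e_{lq}+\overline{H_l}\,e_{-lq}\right).
\]
By (\ref{first}) and (\ref{biorth}),
\[
\langle U^1e_k,e_{k'}\rangle=\langle U^0r_k,e_{k'}\rangle
\]
whenever $k\in S$, $k'=k+lq$, $l\geq1$ and $0<\sigma(k')\leq\Theta$. Conjugating the identity for $-k$ gives it for $l\leq-1$. Both sides vanish if $k'=0$, if $k'=k$, or if $k'-k\notin\Z q$. Hence $\Pi_\Theta U^1e_k=\Pi_\Theta U^0r_k$.

The sums contain at most $\Theta^C$ terms. By (\ref{cost}), for suitable $C_0$,
\[
\|H\|_{C^p}\leq C_p\Theta^{Cp}\,\Gamma^{1/2}\eps.
\]
This is at most $C_p/\Theta$, since $\Gamma\geq\exp(\log^2\Theta)$. With $G=\diag(w')+H$, Lemma \ref{pert} gives (\ref{lin}).
\end{proof}

\section{Exchange of Modes}

We next remove the errors in (\ref{lin}) by iteration. Let $K=Z\log^3M$, and for $i=0,1,2,\ldots$ set
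\[
\eps_i=e^{-K(3/2)^i},\qquad\tau_i=\frac{K}{100\beta M(i+1)^2},\qquad\Theta_i=100\beta M(i+1)^2(3/2)^i.
\]
Then $\eps_{i+1}=\eps_i^{3/2}$, $e^{-\Theta_i\tau_i}=\eps_i$, and $1/\Theta_i\leq\tau_i$. Because $1-1/\ell<1$, we have $\log\Gamma(\Theta_i)\leq CZ(3/2)^i\log^2M$. Thus for large $M$,
\begin{equation}
\Gamma(\Theta_i)\leq\eps_i^{-0.01}\qquad\text{for all }i.\label{gam}
\end{equation}
Also $\sum_i2\tau_i\leq T_*:=K/(25\beta M)$, and
\begin{equation}
e^{-\lambda_b(k)T_*}\geq\eps_0^{0.04}\qquad\text{if }\sigma(k)\leq M.\label{slow}
\end{equation}

\begin{lemma}
\label{step}Let $(r_k)$ be admissible of size $\eps_i$. There is a control $G$ of duration at most $2\tau_i$, vanishing near the ends of its interval, with $\|G\|_{C^p}\leq C_p/\Theta_i$, whose evolution operator $V$ satisfies
\[
\|V-V^0\|\leq\eps_i^{0.99},\qquad\|Ve_k-V^0(e_k+r_k)\|\leq\eps_i^{1.9}\quad(k\in S).
\]
\end{lemma}

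\begin{proof}
Use Lemma \ref{linear} with $\Theta=\Theta_i$, and then set $G=0$ for a time $\tau_i$. During this time all modes outside $E_{\Theta_i}$ are multiplied by at most $\eps_i$. The second norm is thus at most $\Gamma^2\eps_i^2+\eps_i(\Gamma\eps_i+\eps_i)$, and both claims follow from (\ref{gam}).
\end{proof}

\begin{lemma}
\label{clean}Let $(r_k)$ be admissible of size $\eps_i$. There is a control $G$ of duration at most $\sum_{i'\geq i}2\tau_{i'}$, with $\|G\|_{C^p}\leq C_p/M$, whose evolution operator $W$ carries each $e_k+r_k$, $k\in S$, to a nonzero multiple of $e_k$. Moreover $\|W-W^0\|\leq2\eps_i^{0.99}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{step} to the family $(-r_k)$. Since $\|(V-V^0)r_k\|\leq\eps_i^{1.99}$,
\begin{equation}
\|V(e_k+r_k)-V^0e_k\|<3\eps_i^{1.9}.\label{newton}
\end{equation}
Here $V^0e_k=c_ke_k$, with $c_k\geq\eps_i^{0.04}$ by (\ref{slow}). Factoring out the coefficient of $e_k$, we find
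\[
V(e_k+r_k)=c_k(1+O(\eps_i))(e_k+r_k'),\qquad\|r_k'\|\leq6\eps_i^{1.86}\leq\eps_{i+1}.
\]
The family $(r_k')$ is admissible, because $V$ commutes with conjugation and preserves means and the spaces $X_k$.

We repeat with $i+1,i+2,\ldots$, placing the controls end to end. By continuity in $L^2$, each solution is a multiple of $e_k$ at the final time. The multiple is nonzero because the total duration and $\sum\eps_{i'}$ are finite. The bound for $W-W^0$ follows by telescoping a product of contractions.
\end{proof}

We can now move any number of modes through $\pm q$, while keeping the others exactly in place.

\begin{proposition}
\label{move}Let $0<g\leq\beta M$, and let $\pi:S\rightarrow\{k:0<\sigma(k)\leq M\}$ be odd and one-to-one. Suppose that whenever $k'=\pi(k)$ differs from $k$,
\begin{equation}
k'=k\pm q,\qquad k_jk_j'\leq0\ \text{ for all }j,\qquad\lambda_b(k')\leq\lambda_b(k)-g.\label{jump}
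\end{equation}
Then there is a control $G$ of duration at most $4K/g$, with $\|G\|_{C^p}\leq C_p/M$, that carries each $e_k$, $k\in S$, to a nonzero multiple of $e_{\pi(k)}$.
\end{proposition}

\begin{proof}
Let $S'$ be the set of points moved by $\pi$. For $k\in S'$ and $k'=\pi(k)$, we claim that every mode of $X_k$ other than $e_{k'}$ has decay rate at least $\lambda_b(k')+g$. Indeed, the sign condition gives $|2k_j'-k_j|\geq|k_j|$, so that $\lambda_b(2k'-k)\geq\lambda_b(k)$. The claim thus holds for the two neighbors of $k'$ in $k+\Z q$, and follows for the other points by convexity of $\lambda_b$.

First apply Lemma \ref{step} with $i=0$, taking $r_k=\eps_0e_{\pi(k)}$ on $S'$ and $r_k=0$ on $S\setminus S'$. As in the last proof, its evolution operator $V$ carries the modes of $S\setminus S'$ to nonzero multiples of $e_k+r_k'$, with $(r_k')$ admissible of size $\eps_1$. Next apply Lemma \ref{clean} to the set $S\setminus S'$, with $i=1$. These modes are then restored exactly, while for $k\in S'$,
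\[
\left\|WVe_k-W^0V^0(e_k+\eps_0e_{k'})\right\|\leq\eps_0^{1.9}+2\eps_1^{0.99}\leq3\eps_0^{1.48}.
\]
So $WVe_k$ lies in $X_k$ and has norm at most one, and by (\ref{slow}) its coefficient at $e_{k'}$ has modulus at least $\eps_0^{1.04}-3\eps_0^{1.48}\geq\eps_0^2$.

Now set $G=0$ for a time $3K/g$. The modes of $S\setminus S'$ remain pure. For $k\in S'$ the claim shows that the part of the solution orthogonal to $e_{k'}$, divided by the coefficient at $e_{k'}$, now has norm at most $\eps_0^{-2}e^{-3K}=\eps_0$. Thus all our solutions are nonzero multiples of functions $e_{k'}+r''_{k'}$, $k'\in\pi(S)$, where $(r''_{k'})$ is admissible of size $\eps_0$. We finish by applying Lemma \ref{clean} to $\pi(S)$, with $i=0$. The total duration is at most $2T_*+3K/g\leq4K/g$.
\end{proof}

\section{The Operator $\mathcal{S}$}

Proposition \ref{move} can only lower the rate $\lambda_b$. By changing $b$ between moves we shall nevertheless raise $\sigma$, for a whole shell of modes. Changes of $b$ are limited by the modulus of continuity, so each change must serve many modes at once. We fix
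\[
\eta=\frac1{10n\ell}.
\]

\begin{proposition}
\label{shift}There is an integer $Q_0$ such that the following holds for all large $\Lambda$. Let $Q$ be an integer with $Q_0\leq Q\leq\Lambda^{\eta/\ell}$, and let $Q^{-2}\leq\tau\leq1$. Then there is a smooth symmetric coefficient $B(t)+G(x,t)$, of duration at most $C\tau Q\log\Lambda$, with these properties.

(a)\ $B$ is diagonal, $B\geq I$, both $B-I$ and $G$ vanish near the ends of the interval, and
\[
|\partial_t^p(B-I)|\leq C_pQ^{-1}\tau^{-p},\qquad\|G\|_{C^p}\leq C_p/\Lambda.
\]

(b)\ For $0<\sigma(k)\leq\Lambda^{1+\eta}$, the evolution operator $\mathcal{S}$ carries $e_k$ to a nonzero multiple of $e_{\pi(k)}$, where $\pi$ is odd and one-to-one. If $\sigma(k)\leq\Lambda$ then $\pi(k)=k$. Otherwise
\[
\Lambda^{1+\eta}<\sigma(\pi(k))\leq\Lambda^{(1+\eta)^2}.
\]
\end{proposition}

\begin{proof}
Put $\delta=1/Q$ and $M=\Lambda^{(1+\eta)^2}\leq\Lambda^{1+3\eta}$. Let $L_j$ be the largest power of two not exceeding $\Lambda^{1/(2m_j)-\eta}$, and let $L=\min_jL_j$. Then $L$ divides each $L_j$, and $L\geq\frac12\Lambda^{1/\ell-\eta}\geq Q$. By a \textit{class} we mean a coset of $L_1\Z\times\cdots\times L_n\Z$. Every mode will stay in its class.

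Define the \textit{bands}
\[
\Sigma_i=\{k:s_i<\sigma(k)\leq s_{i+1}\},\qquad s_i=\Lambda e^{i\delta}\quad(i\geq0),
\]
and let $i^*=\lceil2\eta Q\log\Lambda\rceil$. The two \textit{terminal} bands $\Sigma_{i^*}$ and $\Sigma_{i^*+1}$ lie in $\{\Lambda^{1+2\eta}<\sigma\leq M\}$. Set $\theta_j(k)=k_j^{2m_j}/\sigma(k)$, so that $\sum_j\theta_j=1$, and
\[
\Sigma_{i,j}=\left\{k\in\Sigma_i:\theta_j(k)>1-\frac1{2n}\right\}.
\]
The index $j$ is read modulo $n$.

We begin by counting points. For $s\geq\Lambda$, the dilation $k_j\mapsto s^{-1/(2m_j)}k_j$ turns a class into a rectangular grid with sides at most $\Lambda^{-\eta}\leq\delta\Lambda^{-\eta/2}$. Its density is
\[
v(s)=\frac{s^\omega}{L_1\cdots L_n},\qquad\omega=\sum_j\frac1{2m_j}\geq\frac2\ell.
\]
For $s=s_i$ the band $\Sigma_i$ becomes the shell $1<\sigma\leq e^\delta$. Its thickness is comparable to $\delta$, and so is much larger than the mesh. The functions $\theta_j$ are unchanged by the dilation. Comparison with volumes shows that in each class and each open orthant,
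\begin{equation}
\Sigma_{i,j}\text{ has at least }c\,\delta\,v(s_i)\text{ points}.\label{room}
\end{equation}

Cut each band into $R$ \textit{layers}, of equal width in $\log\sigma$. A layer of $\Sigma_i$ has at most $C(\delta/R+\Lambda^{-\eta})v(s_i)$ points in each class. We fix the constant $R$ so that this is less than the bound in (\ref{room}). Finally, the whole set $\{\sigma\leq\Lambda^{1+\eta}\}$ has at most $Cv(\Lambda^{1+\eta})$ points in each class. For terminal bands the bound in (\ref{room}) is more than twice this number, since $\delta\Lambda^{\eta\omega}\geq\Lambda^{\eta/\ell}$.

Next we describe the motion of the points. Intersect the layers with $\{\sigma\leq\Lambda^{1+\eta}\}$ and list them from the outermost inward. Split each into $n$ symmetric \textit{packets}, possibly empty, according to the first index $j$ for which $\theta_j\geq1/n$. Number all packets consecutively as $P_1,P_2,\ldots$. Then $\theta_\rho\geq1/n$ on $P_\rho$, and the band containing $P_\rho$ has an index that does not increase with $\rho$.

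The motion takes place in rounds $\rho=1,2,\ldots$. In round $\rho$ the \textit{active} packets are those among $P_1,\ldots,P_\rho$ that have not reached a terminal band. An active packet lying in $\Sigma_i$ is moved into $\Sigma_{i+2,\rho+1}$. Each of its points $k$ is sent to a point $k'$ of the same class, with
\begin{equation}
k_j'\neq0,\qquad k_jk_j'\leq0\qquad\text{for all }j,\label{signs}
\end{equation}
and $-k$ is sent to $-k'$. The targets must be distinct from one another and from the present positions of all the points under consideration.

To see that this is possible, note that by induction $\theta_\rho\geq1/n$ on every active packet at the start of round $\rho$. Also, different active packets lie in different bands, as an earlier packet started no lower and has made more jumps. If $\Sigma_{i+2}$ is not terminal, then $\Sigma_{i+2,\rho+1}$ is unoccupied: on it $\theta_\rho<1/(2n)$, and the points that have not yet moved have $\sigma\leq s_{i+1}$. No other packet is sent there, and by (\ref{room}) it has, in each class and orthant, more points than the packet has in that class. So the targets can be chosen one pair $\pm k$ at a time. If $\Sigma_{i+2}$ is terminal, the same is true by the last count above. After at most $CQ\log\Lambda$ rounds all packets lie in terminal bands.

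It remains to realize a round by a coefficient. In round $\rho$ let $b_j=1+10n\delta$ for $j\equiv\rho$, and $b_j=1$ for the other $j$. For a jump from $k\in\Sigma_i$ to $k'$ we have, if $Q_0$ is large,
\[
\lambda_b(k)\geq s_i(1+10\delta),\qquad\lambda_b(k')\leq s_ie^{3\delta}(1+5\delta)\leq s_i(1+9\delta).
\]
By (\ref{signs}) the components of $q=k'-k$ are nonzero multiples of $L$. Thus Proposition \ref{move} applies with $\beta=2$ and $g=\delta\Lambda$. We use it once for each pair $\pm q$ occurring in the round, taking for $S$ the present positions of all the points, including those with $0<\sigma\leq\Lambda$.

Since $|q_j|\leq2M^{1/(2m_j)}$ and $L_j$ divides $q_j$, there are at most $C\Lambda^{5n\eta/2}$ such pairs. From (\ref{zee}) and $Q\leq\Lambda^{\eta/2}$ we get $Z\leq C\Lambda^{1-1/\ell+9\eta/2}$, while $g\geq\Lambda^{1-\eta/2}$. The moves of one round therefore take a time at most
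\[
C\Lambda^{5n\eta/2}\,\Lambda^{-1/\ell+5\eta}\log^3\Lambda\leq C\Lambda^{-1/(2\ell)}\log^3\Lambda\leq\Lambda^{-\eta}\leq\tau.
\]
Before these moves we change $B$ smoothly from $I$ to $\diag(b)$ in time $\tau$, and afterwards we change it back in time $\tau$. This only multiplies modes by positive numbers. Each round lasts at most $3\tau$, and (a) and (b) follow.
\end{proof}

From now on we write
\[
\Lambda_r=\exp\left((1+\eta)^r\right),\qquad\Omega_r=\{k:\Lambda_r<\sigma(k)\leq\Lambda_{r+1}\},
\]
and let $\mathcal{S}_r$ denote an operator given by Proposition \ref{shift} with $\Lambda=\Lambda_r$. Up to nonzero factors, it fixes the modes of $E_{\Lambda_r}$ and moves those of $\Omega_r$ into $\Omega_{r+1}$. It exists only for large $r$, so the lowest modes need separate treatment.

\begin{lemma}
\label{low}Given $r_0$, there are $r_1\geq r_0$ and a smooth symmetric coefficient $A\geq\frac12I$, of duration at most $\frac14$ and equal to $I$ near the ends of its interval, with the following property. For $0<\sigma(k)\leq\Lambda_{r_0}$, its evolution operator $\mathcal{S}_*$ carries $e_k$ to a nonzero multiple of $e_{\pi(k)}$, where $\pi$ is an odd one-to-one map into $\Omega_{r_1}$.
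\end{lemma}

\begin{proof}
We move one pair $\pm k$ at a time. Choose $j$ with $k_j\neq0$. Since $n\geq2$, if $r_1$ is large there is an unused $k'\in\Omega_{r_1}$ with $k_j'=0$, and with $k_i'\neq0$ and $k_ik_i'\leq0$ for $i\neq j$. Let $b_j=\sigma(k')+1$, and $b_i=1$ for $i\neq j$. Then (\ref{jump}) holds with $q=k'-k$ and $g=1$, and Proposition \ref{move} applies with $Q=L=1$ and $M$ large.

We join these finitely many coefficients to each other, and to $I$, by smooth diagonal matrices independent of $x$. Replacing $A(x,t)$ by $\phi'(t)A(x,\phi(t))$, with $\phi'\geq1$ and $\phi'=1$ near the ends, shortens the duration as much as we wish and does not change the evolution operator.
\end{proof}

\section{A Constant Fundamental Solution}

We come to the main result.

\begin{theorem}
\label{main}Let $n\geq2$, and let $m_1,\ldots,m_n$ be any positive integers.

(a)\ There is a real symmetric matrix $A=B(t)+G(x,t)\geq\frac12I$ on $\T^n\times\R$, equal to $I$ outside $0<t<1$, with $G\in C^\infty$, $B$ diagonal, and
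\begin{equation}
|B(t)-B(t')|\leq C\mu(|t-t'|)\qquad\text{for small }|t-t'|,\label{modulus}
\end{equation}
such that $U(1,0)=\Pi_0$. That is, the fundamental solution of (\ref{op}) satisfies (\ref{const}), and every solution with initial data in $L^2(\T^n)$ at $t=0$ is constant for $t\geq1$.

(b)\ For every $\eps>0$ there is a matrix of the same form and regularity, with $|A-I|\leq\eps$ and $A=I$ outside $0<t<\eps$, such that $U(\eps,0)$ has finite rank.
\end{theorem}

\begin{proof}
For $r\geq r_0$, with $r_0$ large, construct $\mathcal{S}_r$ with
\[
Q=\left\lfloor\Lambda_r^{\eta/\ell}\right\rfloor,\qquad\tau=\frac1{r^3Q\log\Lambda_r}.
\]
Its duration is at most $Cr^{-3}$. Since $\log(1/\tau)$ is comparable to $\log\Lambda_r$, and $\log\log(1/\tau)$ to $r$, we have $1/Q\leq C\mu(\tau)$. Near zero $\mu(h)$ increases and $\mu(h)/h$ decreases. Hence on the interval of $\mathcal{S}_r$, for small $|t-t'|$,
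\begin{equation}
|B(t)-B(t')|\leq\frac CQ\min\left(1,\frac{|t-t'|}\tau\right)\leq C\mu(|t-t'|),\label{local}
\end{equation}
with $C$ independent of $r$.

Place the coefficients of $\mathcal{S}_r,\mathcal{S}_{r+1},\mathcal{S}_{r+2},\ldots$ end to end, in this order. The result has duration at most $Cr^{-2}$; call its evolution operator $\mathcal{C}_r$. A solution starting at $e_k$, with $\sigma(k)\leq\Lambda_r$, is a multiple of $e_k$ after each stage, and hence at the end. A solution starting at $e_k$, with $k\in\Omega_r$, is successively a multiple of a mode in $\Omega_{r+1},\Omega_{r+2},\ldots$. By continuity in $L^2$ its final value is orthogonal to every mode, and so is zero. Thus
\begin{equation}
\mathcal{C}_re_k=0\quad(k\in\Omega_r),\qquad\mathcal{C}_rE_{\Lambda_{r+1}}\subset E_{\Lambda_r}.\label{kill}
\end{equation}

Let $t_r$ be the sum of the durations of $\mathcal{C}_r,\mathcal{C}_{r+1},\ldots$, so that $t_r\leq C/r$. We put the coefficient of $\mathcal{C}_r$ on $[t_{r+1},t_r]$, for every $r\geq r_0$. The higher shells are thus removed first. By (\ref{kill}), $U(t_{r_0},t_r)$ maps $E_{\Lambda_r}$ into $E_{\Lambda_{r_0}}$. For any $f\in L^2(\T^n)$,
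\[
\left\|U(t_{r_0},0)f-U(t_{r_0},t_r)\Pi_{\Lambda_r}f\right\|\leq\left\|U(t_r,0)f-\Pi_{\Lambda_r}f\right\|\longrightarrow0
\]
as $r\rightarrow\infty$. Hence the range of $U(t_{r_0},0)$ lies in the finite dimensional space $E_{\Lambda_{r_0}}$.

Set $A=I$ at all other times. The parts $G$ of the various stages have disjoint supports and common $C^p$ bounds, so their sum is smooth. As $B=I$ at the ends of each stage, (\ref{local}) implies (\ref{modulus}). Both $t_{r_0}$ and $\sup|A-I|$ tend to zero as $r_0\rightarrow\infty$. This proves (b).

For (a) we continue after $t_{r_0}$ with the coefficient of Lemma \ref{low}, counting its difference from $I$ as part of $G$, and then with that of $\mathcal{C}_{r_1}$. By (\ref{kill}), $\mathcal{C}_{r_1}\mathcal{S}_*$ annihilates every function in $E_{\Lambda_{r_0}}$ with mean zero. For large $r_0$ the total duration is at most $\frac12$. Since constants and means are preserved, $U(1,0)=\Pi_0$.
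\end{proof}

Suppose instead that $\partial_tA$ is bounded. The quotient $\mathcal{N}=\langle A\D u,\D u\rangle/\|u\|^2$ of a nonzero solution then satisfies $\mathcal{N}'\leq C\mathcal{N}$, so that $\|u(t)\|\geq\exp(-Ce^{Ct})$, with $C$ depending on $A$ and $u$; see \cite{AN2}. All solutions together can come close to this rate.

\begin{theorem}
\label{smooth}There is a real symmetric matrix $A\geq\frac12I$ on $\T^n\times[0,\infty)$, bounded together with each of its derivatives, such that for all large $t$,
\[
\|U(t,0)-\Pi_0\|\leq\exp\left(-e^{ct/\log t}\right).
\]
\end{theorem}

\begin{proof}
Now construct $\mathcal{S}_r$, $r\geq r_0$, with $Q=Q_0$ and $\tau=1$. Its coefficient has $C^p$ bounds independent of $r$, and duration at most $C\log\Lambda_r$. Let a \textit{pause} mean the coefficient $I$ for one unit of time.

For an integer $J>r_1$ form the following cycle. Begin with a pause. For $r=J-1,J-2,\ldots,r_0$ in turn, apply $\mathcal{S}_r,\ldots,\mathcal{S}_{J-1}$ and a pause. End with $\mathcal{S}_*,\mathcal{S}_{r_1},\ldots,\mathcal{S}_{J-1}$ and a pause.

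Split a function of mean zero into its components in $E_{\Lambda_{r_0}}$, in the shells $\Omega_{r_0},\ldots,\Omega_{J-1}$, and in $E_{\Lambda_J}^\perp$. The solution starting from each component lies in $E_{\Lambda_J}^\perp$ at the start of some pause. So on functions of mean zero the cycle has norm at most $(J+2)e^{-\Lambda_J}$. Its duration is at most $CJ(1+\eta)^J$.

Run the cycles for $J=r_1+1,r_1+2,\ldots$ in succession. If $c$ is small and $t$ large, every cycle with $\log\Lambda_J=(1+\eta)^J\leq ct/\log t$ is complete by time $t$. The largest such $J$ gives the result, with a smaller $c$.
\end{proof}

\section{Scalar Conductivities and Drifts}

In this section $m_1=\cdots=m_n=1$. We fix $0<\kappa\leq\frac12$ and consider coefficients of two special types:
\[
\text{(I)}\quad a(x,t)I,\quad a\text{ scalar};\qquad\qquad\text{(II)}\quad\kappa I+\Psi(x,t),\quad\Psi^T=-\Psi.
\]
For type (II), equation (\ref{heat}) is the advection-diffusion equation
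\begin{equation}
\partial_tu+v\cdot\nabla u=\kappa\Delta u,\qquad v_j=-\sum_i\partial_i\Psi_{ij},\qquad\dv v=0,\label{drift}
\end{equation}
and $\Psi$ is a \textit{stream matrix} for $v$.

We use standard facts about $H$-convergence of matrices with fixed ellipticity bounds \cite{MT}. It is local and metrizable, it implies strong convergence of the resolvents in $L^2$, and it is preserved by adding a constant antisymmetric matrix. Rapidly oscillating periodic matrices $H$-converge to their homogenized matrix. The approximation by scalars below is due to Marino and Spagnolo \cite{MS}.

\begin{lemma}
\label{homog}Let $A$ be smooth and symmetric on $\T^n\times[0,T]$, with $\frac12I\leq A\leq\beta I$. For either type, the evolution operator of $A$ is a strong limit of evolution operators of smooth coefficients of that type, with $a=1$, respectively $\Psi=0$, near $t=0$ and $t=T$. These may be chosen with
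\[
C^{-1}\leq a\leq C,\qquad|a-1|\leq C\sup|A-I|^{1/2},\qquad|\Psi|\leq C.
\]
\end{lemma}

\begin{proof}
By the energy inequality, almost everywhere convergence of coefficients with fixed ellipticity bounds implies strong convergence of evolution operators. So we may ignore the smoothness and end conditions, and may assume that $A$ is constant on each cell of a rectangular partition of $\T^n\times[0,T]$. We treat each time interval separately. By the Trotter--Kato theorem it suffices to approximate there in the sense of $H$-convergence. By locality and a rotation we may take $A=\diag(b)$.

For type (I), let $b_*=\max_jb_j$. Let $a_j$ be a periodic function of one variable, taking the values $1\pm(1-b_j/b_*)^{1/2}$ on the two halves of its period. Its arithmetic mean is $1$ and its harmonic mean is $b_j/b_*$. The cell problems for $b_*\prod_ja_j(x_j)$ are solved by functions of one variable, and its homogenized matrix is $\diag(b)$.

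For type (II), suppose a diagonal matrix $B\geq\kappa I$ is an $H$-limit of matrices of this type. For $i\neq j$, let $\Psi_0$ have entries $\rho$ and $-\rho$ in the places $(i,j)$ and $(j,i)$, and zeros elsewhere. Then $B\pm\Psi_0$ are also such limits. Layering them in equal proportions, perpendicular to the $x_i$ axis, gives the matrix $B$ with $B_{jj}$ increased by $\rho^2/B_{ii}$. Starting from $\kappa I$, we reach $\diag(b)$ in $n$ such steps, each with $\rho\leq\beta$.
\end{proof}

These approximations do not preserve the spaces $X_k$. To correct them we need a version of Lemma \ref{step} for arbitrary errors, though now without uniformity in $S$.

\begin{lemma}
\label{free}Let $b=(1,\ldots,1)$ and $Q=L=1$, and fix $M$ and $S$. For all sufficiently large $i$, Lemma \ref{step} holds without the requirement $r_k\in X_k$, provided that $G$ is allowed arbitrary frequencies in $x$.
\end{lemma}

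\begin{proof}
We repeat the proof of Lemma \ref{linear} with $B=I+w'$, where $w$ now takes values in the symmetric matrices, so that $n'=n(n+1)/2$. The vectors $lq$, $l\geq1$, are replaced by one vector $q'$ from each pair $\pm q'$ in $\Z^n$ with $0<|q'|\leq2\Theta^{1/2}$.

For $k'=k+q'$, the vector $y(k)$ lists the entries of $k'k'^T-kk^T$ on and above the diagonal, the latter doubled. It determines $kq'^T+q'k^T$, and hence $k$. Its pairing with the identity matrix is the integer $|k'|^2-|k|^2$. So Lemma \ref{moment} applies with $d$ and $N$ equal to the number of points of $S$. We obtain Lemma \ref{linear}, for large $\Theta$, with $\Gamma=\exp(C(S)\log^2\Theta)$. This $\Gamma$ satisfies (\ref{gam}) for large $i$, and the proof of Lemma \ref{step} is unchanged.
\end{proof}

\begin{theorem}
\label{scalar}Let $n\geq2$.

(a)\ There is a continuous positive function $a$ on $\T^n\times[0,1]$ such that every solution of $\partial_tu=\dv(a\nabla u)$ with $u(0)\in L^2(\T^n)$ is constant at $t=1$.

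(b)\ For each $0<\kappa\leq\frac12$ there is a bounded stream matrix $\Psi$ such that the same is true for (\ref{drift}).

Both $a$ and $\Psi$ are smooth outside a closed countable set of times.
\end{theorem}

\begin{proof}
Consider one of the smooth stages $\mathcal{S}_r$ or $\mathcal{S}_*$ in the proof of Theorem \ref{main}(a). It carries finitely many prescribed modes $e_k$ to nonzero multiples of $e_{\pi(k)}$. We show that a coefficient of either type can do the same in at most twice the time.

Let $S$ be the range of $\pi$, and fix $M$ accordingly. Choose $i$ so large that Lemma \ref{free} applies from $i$ on, and that $\sum_{i'\geq i}2\tau_{i'}$ is less than the duration of the stage. By Lemma \ref{homog}, a coefficient of the given type carries the prescribed modes to nonzero multiples of functions $e_k+r_k$, $k\in S$, with $\|r_k\|\leq\eps_i$. The family $(r_k)$ is admissible except for the condition $r_k\in X_k$.

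Lemma \ref{free} gives a smooth coefficient $I+G$ for which (\ref{newton}) holds. This is a finite set of strict inequalities, so it still holds after $I+G$ is replaced by a good enough approximation from Lemma \ref{homog}. As in Lemma \ref{clean}, the errors are now of size $\eps_{i+1}$. Continuing indefinitely removes them exactly.

We make this replacement at every stage. The new coefficients have common ellipticity bounds and total duration at most one. The proof that $U(1,0)=\Pi_0$ used only the action of the stages on modes, and so it applies again.

Finally, for type (I), enumerate the stages, and at the $\nu$th take $i$ so large that $|a-1|\leq1/\nu$ throughout its corrections. By the bound in Lemma \ref{homog}, for each $\eps>0$ only finitely many of the smooth portions of $a$ have $\sup|a-1|>\eps$. Thus $a$ is a uniform limit of smooth functions.
\end{proof}

\section{Mapping Properties}

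We return to arbitrary $m_1,\ldots,m_n$, and set $\gamma_j=\ell/(2m_j)$. For $s\in\R$, let $W_s^{0,2}(\T^n\times\R)$ and $W_s^{\ell,2}(\T^n\times\R)$ be the spaces with the respective norms
\[
\|e^{st}u\|_2,\qquad\qquad\|e^{st}\partial_tu\|_2+\sum_{\alpha\cdot\gamma\leq\ell}\|e^{st}\partial_x^\alpha u\|_2,
\]
where $\|\cdot\|_2$ is the norm of $L^2(\T^n\times\R)$. For $A=I$, the Fourier transform shows that (\ref{mapit}) is an isomorphism if and only if $s$ is none of the numbers $\sigma(k)$.

\begin{theorem}
\label{mapping}Let $A$ be the matrix of Theorem \ref{main}(a) on $0\leq t\leq1$, continued with period one in $t$.

(a)\ Every solution of $\mathcal{L}u=0$ on $\T^n\times\R$, or on $\T^n\times(-\infty,0)$, is constant. No growth condition is needed.

(b)\ The mapping (\ref{mapit}) is an isomorphism if and only if $s\neq0$.
\end{theorem}

\begin{proof}
(a)\ We have $U(\nu+1,\nu)=\Pi_0$ for every integer $\nu$. So $u$ equals its mean at every time, and the mean is conserved.

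(b)\ The mapping is bounded, and it commutes with $\Pi_0$. On functions independent of $x$ it is $d/dt$, which is an isomorphism of the weighted spaces if and only if $s\neq0$. We show that on functions of mean zero it is an isomorphism for every $s$. By (a) it is one-to-one there.

Let $f\in W_s^{0,2}$ have mean zero for each $t$, and let $f_\nu$ be its part supported in $\nu\leq t<\nu+1$. Let $u_\nu$ solve $\mathcal{L}u_\nu=f_\nu$ and vanish for $t\leq\nu$. Then $u_\nu$ has mean zero, so it also vanishes for $t\geq\nu+2$. Moreover
\begin{equation}
\|\partial_tu_\nu\|_2+\sum_{\alpha\cdot\gamma\leq\ell}\|\partial_x^\alpha u_\nu\|_2\leq C\|f_\nu\|_2,\label{apriori}
\end{equation}
with $C$ independent of $\nu$. To see this, apply the energy inequality to $\partial_j^{m_j}u_\nu$, $1\leq j\leq n$, first for Fourier--Galerkin approximations. The commutators with $A$ involve only derivatives with $\alpha\cdot\gamma<\ell$, and are absorbed by interpolation, because all $x$ derivatives of $A$ are bounded. The bound for $\partial_tu_\nu$ then comes from the equation.

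On the support of $u_\nu$ the weight is comparable to $e^{s\nu}$, and these supports have bounded overlap. By (\ref{apriori}), $u=\sum_\nu u_\nu$ belongs to $W_s^{\ell,2}$, and $\mathcal{L}u=f$.
\end{proof}

\section{Examples}

\begin{example}
Regard the matrix of Theorem \ref{main}(a), with all $m_j=1$, as a periodic matrix on $\R^n$. The fundamental solution $\widetilde F$ of (\ref{heat}) in $\R^n$ lies between two Gaussians, by the bounds of Aronson \cite{AR}. Nevertheless its translates add up exactly to a constant:
\[
\sum_{z\in\Z^n}\widetilde F(x,1;y+2\pi z,0)=(2\pi)^{-n}\qquad(x,y\in\R^n).
\]
Equivalently, a uniformly elliptic diffusion on the torus can be exactly uniformly distributed at time one, from every starting point.
\end{example}

\begin{example}
Consider equations (\ref{heat}) on $\T^n$, $n\geq2$, whose coefficients have bounded $x$ derivatives of all orders, and modulus of continuity $Ch\log^\theta(1/h)$ in $t$. This class contains an equation satisfying (\ref{const}) if and only if $\theta>1$. Sufficiency is Theorem \ref{main}. For $\theta\leq1$ the Osgood condition holds, and $U(1,0)$ is one-to-one by the backward uniqueness theorem of \cite{DP}. That theorem is stated in $\R^n$ and allows bounded lower order terms, so it applies to a periodic solution multiplied by $\exp(-\sqrt{1+|x|^2})$.
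\end{example}

\begin{example}
For $n=2$ and $(m_1,m_2)=(1,2)$, the operator with $A=I$ is
\[
\mathcal{L}u=\partial_tu-\partial_1^2u+\partial_2^4u,
\]
with exceptional weights $k_1^2+k_2^4$, $k\in\Z^2$. Continue the matrix of Theorem \ref{main}(b) with period one in $t$. This is an arbitrarily small uniform perturbation of $A=I$, yet its period map has finite rank. The space of all solutions on $\T^2\times\R$ is therefore finite dimensional. With the matrix of Theorem \ref{main}(a), the only Floquet solutions are the constants, and only the weight $s=0$ remains exceptional.
\end{example}

\end{document}
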